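# Large data in the critical space for the intermediate NLS and the Calogero–Moser derivative NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intermediate nonlinear Schrödinger equation is locally well-posed in the critical space $L^2(\mathbb R)$ for all data and all parameters, integrable or not. It is globally well-posed for all data in the defocusing case, and below the Calogero–Moser soliton mass in the focusing case. For the Calogero–Moser derivative NLS, without a Hardy space assumption, we prove global Strichartz bounds and scattering in the same range. For the focusing Calogero–Moser equation we classify the non-scattering data at the soliton mass. We also show that, with no restriction on the mass, an open dense set of data in $L^2(\mathbb R)$ gives global solutions that scatter.

## 1. Introduction

Write $D=-i\partial$, $\Pi=\mathbf 1_{D>0}$ and $M(u)=\|u\|_2^2$. Let $S(t)=e^{it\partial^2}$, with kernel $K_t(x)=(4\pi it)^{-1/2}e^{ix^2/4t}$. The intermediate NLS is

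$$iu_t+u_{xx}=\beta u\,(D+D\coth hD)|u|^2+\gamma|u|^2u,\qquad \beta,\gamma\in\mathbb R,\quad 0<h\le\infty. \tag{INLS}$$

This is the equation of [CFL1] with time reversed. For $h=\infty$ and $\gamma=0$ it is the Calogero–Moser derivative NLS

$$iu_t+u_{xx}=2\beta u\,D\Pi|u|^2, \tag{CM}$$

whose Lax operator is $L_u=D+\beta u\Pi\bar u$. The critical space is $L^2(\mathbb R)$. Put

$$M_*=\infty\ \text{ if }\beta\ge0\text{ (defocusing)},\qquad M_*=2\pi/|\beta|\ \text{ if }\beta<0\text{ (focusing)}.$$

### Previous results

Local well-posedness of (INLS) in $H^s$ was proved for $s>\frac12$ by de Moura and Pilod [dMP]. Chapouto, Forlano and Laurens lowered this to $s>\frac14$ [CFL1] and then to $s>0$ [CFL2]. They obtained global solutions for $\gamma=0$ and small mass. Hadama [H] proved global well-posedness in $L^2$ for small mass, with scattering for (CM). Large defocusing solutions were known to be global in $H^1$ [dM].

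For $\gamma=0$ and $|\beta|=1$, [CFL2] introduces the threshold $M^*$ of masses below which the flow preserves $L^2$-equicontinuity. The authors conjecture that $M^*=\infty$ in the defocusing case. For focusing (CM) they note that $M^*\le2\pi$ and leave equality open.

More is known for (CM) with *chiral* data, meaning $u=\Pi u$, a condition that (INLS) does not preserve. Following Gérard and Lenzmann [GL], Killip, Laurens and Vişan [KLV] proved global well-posedness for chiral $L^2$ data of mass below $M_*$. In that class, Chen [Ch] proved defocusing scattering, [KLMV] proves dispersive decay for small mass, and [SR] treats soliton resolution. For focusing (CM), smooth solutions can blow up with mass just above $M_*$ [KKK], and Kim and Kwon [KK] describe the possible asymptotics of $H^1$ solutions.

### Results

A *solution* is a function $u\in C(I;L^2)$ that, near each time, is a limit in $C_tL^2$ of Schwartz solutions. Let
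$$Z(I)=C_b(I;L^2)\cap L^4(I;L^\infty).$$
Let $\Delta_0=\mathbf 1_{|D|\le1}$ and $\Delta_j=\mathbf 1_{2^{j-1}<|D|\le2^j}$ for $j\ge1$. Smoothness of maps is understood over $\mathbb R$.

**Theorem 1.** Let $\beta,\gamma\in\mathbb R$, $0<h\le\infty$, and $\nu=|\gamma|+|\beta|/h$.

**(a)** Every $u_0\in L^2(\mathbb R)$ generates a unique maximal solution of (INLS), and its mass is conserved. For each compact interval $I\ni0$ in its lifespan, the data-to-solution map is defined and $C^\infty$ from an $L^2$-neighbourhood of $u_0$ into $Z(I)$.

**(b)** If $M(u_0),M(v_0)\le M<M_*$, the solutions are global, and
$$\|u-v\|_{Z([-T,T])}\le Ce^{C\nu^2T}\|u_0-v_0\|_2,\qquad C=C(\beta,M).$$
Below mass $M_*$ the equation is also globally well-posed in $H^s$ for $0<s<1$.

**(c)** If in addition $\gamma=0$, then
$$\sup_{t\in\mathbb R}\|\Delta_ju(t)\|_2\le C\sum_{k\ge0}(1+|j-k|)2^{-|j-k|/2}\|\Delta_ku_0\|_2,$$
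with $C=C(\beta,M,h)$ uniform for $h\ge1$. Hence bounded $L^2$-equicontinuous sets, and bounded sets in $H^s$ with $0<s<\frac12$, remain so uniformly in time.

In particular the conjecture $M^*=\infty$ of [CFL2] holds, and $M^*=2\pi$ for focusing (CM).

A global solution *scatters* if $\|u(t)-S(t)u_\pm\|_2\to0$ as $t\to\pm\infty$ for some $u_\pm\in L^2$.

**Theorem 2.** Every solution of (CM) with $M(u_0)\le M<M_*$ scatters and satisfies
$$\|u\|_{Z(\mathbb R)}\le C\|u_0\|_2,\qquad \|u(t)\|_\infty\le C|t|^{-1/2}\|u_0\|_1,\qquad C=C(\beta,M).$$
The maps $u_0\mapsto u_\pm$ are bi-Lipschitz bijections of $\{M(u)\le M\}$.

For $u\in L^2$ and $\alpha\in\mathbb R$, an *eigenvalue* of $L_u+2\alpha x$ is a real $\lambda$ such that $(L_u+2\alpha x)\psi=\lambda\psi$ in distributions for some nonzero $\psi\in L^2\cap L^\infty$. Define
$$\mathcal G=\{u\in L^2:\ L_u+2\alpha x\text{ has no eigenvalue, for every }\alpha\in\mathbb R\}.$$

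**Theorem 3.** Consider (CM) with $\beta=-1$ and arbitrary mass.

**(a)** $\mathcal G$ is open and dense in $L^2(\mathbb R)$. Moreover, $\mathcal G\cap H^k$ is dense in $H^k$ for every $k\in\mathbb N$.

**(b)** If $u_0\in\mathcal G$, the solution is global, belongs to $Z(\mathbb R)$, and scatters.

**(c)** The data of mass $2\pi$ outside $\mathcal G$ are exactly
$$e^{i(\alpha x^2+\lambda x+\theta)}\frac{\sqrt{2\eta}}{x-x_0+i\eta},\qquad \alpha,\lambda,\theta,x_0\in\mathbb R,\quad\eta>0.$$

**(d)** For Schwartz data, the forward lifespan equals $\inf\{t>0:\ L_{u_0}+x/(2t)\text{ has an eigenvalue}\}$.

The data in (c) generate the solitons of [GL] when $\alpha=0$. When $\alpha\ne0$ they generate the pseudo-conformal images of solitons, which blow up. So $M_*$ is sharp for (CM). We do not claim that it is sharp at finite depth.

### Method

We show that for $t>0$ the solution of (CM) is

$$u(t,x)=\int K_t(x-y)\,\overline{m_{t,x}(y)}\,u_0(y)\,dy, \tag{1.1}$$

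where $m=m_{t,x}$ solves $L_qm=0$ and $m(+\infty)=1$, with $q(y)=e^{i(y-x)^2/4t}u_0(y)$. The main estimate, Proposition 2.1, bounds the total variation of $m$ in terms of the mass alone. The solution, and all its derivatives with respect to the data, are then controlled pointwise by Carleson maximal functions. This allows us to treat (INLS) as a semilinear perturbation of the nonlinear flow (CM).

Several ideas come from earlier work.

- Commuting a Lax pair with $x$ underlies the explicit formulas of Gérard [G] and [KLV]. The non-chiral Lax pair is in [KK, CFL1].
- Jost functions for (CM) are studied in [FR]. Flow formulas involving them are the subject of the recent preprint [J], whose text was not available to me.
- Control of scattering transforms by maximal functions goes back to Christ and Kiselev [CK] and to Nachman, Regev and Tataru [NRT].
- The perturbation formula (5.1) is the classical one of Alekseev and Gröbner.

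### Quoted results and conventions

We use the Strichartz estimate $\|S(t)f\|_{L^4_tL^\infty_x}\lesssim\|f\|_2$ and the Carleson–Hunt theorem [CH]:

$$\|f^*\|_2\lesssim\|f\|_2,\qquad f^*(\lambda):=\sup_a\Big|\int_{-\infty}^ae^{-i\lambda y}f(y)\,dy\Big|. \tag{1.2}$$

We also use classical existence ([dMP]; see also [CFL1, §5]):

**(E)** For $u_0\in H^\infty$, (INLS) has a solution in $C([-T,T];H^\infty)$, where $T>0$ depends only on $\|u_0\|_{H^1}$ and the parameters.

If $u_0$ lies in the Schwartz class $\mathcal S$, this solution lies in $C^1_t\mathcal S$. Indeed, it solves $iu_t+u_{xx}=Vu$ with $V\in C_tH^\infty$, so the usual energy estimates for $x^j\partial^ku$ close by induction on $j$.

Two further results are stated where they are used: isospectrality at finite depth, and the Sard–Smale theorem.

The map $\mathcal Cf(x)=\overline{f(-x)}$ commutes with real Fourier multipliers. Hence $\mathcal Cu(-t)$ is a solution whenever $u(t)$ is, and it suffices to study positive times.

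## 2. An Agmon inequality for the Lax operator

Let $\mathcal A$ be the Banach space of absolutely continuous functions with $m'\in L^1(\mathbb R)$, normed by
$$\|m\|_{\mathcal A}=|m(+\infty)|+\|m'\|_1\ \ge\ \|m\|_\infty.$$
For $q\in L^2$, the operator $L_q$ maps $\mathcal A$ boundedly into $L^1$.

**Proposition 2.1.** Let $M<M_*$. There is $A=A(\beta,M)$ such that, whenever $M(q)\le M$ and $m\in\mathcal A$,
$$\|m\|_\infty^2\le A\big(|m(+\infty)|^2+\|m\,L_qm\|_1\big).$$

*Proof.* By translation it suffices to bound $|m(0)|^2$. Steps 1 and 2 hold for any finite $M$.

**Step 1: an identity for Poisson averages.** Put $F=\bar qm$, $g=2\operatorname{Re}(i\bar mL_qm)$ and $G=\|g\|_1$. Then
$$(|m|^2)'=2\beta\operatorname{Im}(\bar F\,\Pi F)+g.$$
The first term on the right has integral zero, so

$$|m(-\infty)|^2\le|m(+\infty)|^2+G. \tag{2.1}$$

For $\eta>0$ define $\phi(y)=y/(y^2+\eta^2)$ and
$$w(\eta)=\frac1\pi\int\frac{\eta\,|m|^2}{y^2+\eta^2}\,dy,\qquad a(\eta)=\int\frac{yF}{y^2+\eta^2}\,dy,\qquad b(\eta)=\int\frac{\eta F}{y^2+\eta^2}\,dy.$$
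Since $\partial_\eta\frac{\eta}{y^2+\eta^2}=-\phi'(y)$, we have $w'=\frac1\pi\int\phi\,(|m|^2)'$. Also,
$$2\int\phi\operatorname{Im}(\bar F\,\Pi F)=-i\int\bar F\,[\phi,\Pi]F.$$
The commutator $[\phi,\Pi]$ has the rank-two kernel
$$\frac i{2\pi}\,\frac{\phi(x)-\phi(y)}{x-y}=\frac i{2\pi}\,\frac{\eta^2-xy}{(x^2+\eta^2)(y^2+\eta^2)}.$$
Therefore, with $r=\frac1\pi\int\phi g$,

$$w'=\frac\beta{2\pi^2}\big(|b|^2-|a|^2\big)+r,\qquad |r|\le\frac G{2\pi\eta},\qquad\int_0^\infty|r|\,d\eta\le\frac G2. \tag{2.2}$$

**Step 2: a Gronwall argument across scales.** Put $W=w+G$. Suppose that

$$W(R)\le C_0(\eta/R)^\vartheta\,W(\eta)\qquad\text{for }0<R\le\eta, \tag{2.3}$$

where $0<\vartheta\le1$, and $\vartheta<1$ if $\beta<0$. We claim that

$$|m(0)|^2\le C(\beta,M,C_0,\vartheta)\big(|m(+\infty)|^2+G\big). \tag{2.4}$$

Let $W^\sharp(\eta)=\sup_{R\ge\eta}W(R)$, which is bounded. Let $\mu(R)=\|q\|_{L^2(R/2<|y|\le R)}$, so that
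$$\int_0^\infty\mu(R)^2\,\frac{dR}R=M(q)\log2.$$
We have $\int_{|y|\le R}|m|^2\le2\pi RW(R)$. Cauchy–Schwarz and (2.3) then give
$$\int_{2^{j-1}\eta<|y|\le2^j\eta}|F|\ \lesssim\ \big(\eta W^\sharp(\eta)\big)^{1/2}\mu(2^j\eta)\cdot\begin{cases}2^{j/2},&j\ge0,\\2^{(1-\vartheta)j/2},&j<0.\end{cases}$$
On this annulus the kernel of $a$ is $O(\eta^{-1}2^{-|j|})$, and the kernel of $b$ is $O(\eta^{-1}\min(1,4^{-j}))$. Hence
$$|a|^2\lesssim\frac{W^\sharp}\eta\Big(\sum_{j\in\mathbb Z}2^{-|j|/2}\mu(2^j\eta)\Big)^2,\qquad |b|^2\lesssim\frac{W^\sharp}\eta\Big(\sum_{j\in\mathbb Z}2^{-(1-\vartheta)|j|/2}\mu(2^j\eta)\Big)^2.$$

By the signs in (2.2), an upper bound for $-W'$ needs only the estimate on $a$ when $\beta\ge0$, and only the estimate on $b$ when $\beta<0$. In either case, Minkowski's inequality in $L^2(d\eta/\eta)$ gives a function $k\ge0$ with
$$-W'\le kW^\sharp+|r|,\qquad\int_0^\infty k\,d\eta\le C(\beta,M,C_0,\vartheta).$$
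Integrating,
$$W(\eta)\le W(\infty)+\frac G2+\int_\eta^\infty kW^\sharp.$$
The right side is nonincreasing in $\eta$, so it also bounds $W^\sharp(\eta)$. Gronwall's inequality gives $W^\sharp\le(W(\infty)+G/2)e^{\int k}$. Finally,
$$w(0+)=|m(0)|^2,\qquad 2w(\infty)=|m(+\infty)|^2+|m(-\infty)|^2.$$
Together with (2.1), this proves (2.4).

**Step 3: verification of (2.3).** The function $\eta W(\eta)$ is nondecreasing. So (2.3) always holds with $\vartheta=C_0=1$, which settles the case $\beta\ge0$.

For $\beta<0$, Cauchy–Schwarz gives
$$|a|^2+|b|^2\le M\int\frac{|m|^2}{y^2+\eta^2}\,dy=\frac{\pi Mw}\eta.$$
By (2.2), $\eta|W'|\le\vartheta W$ with $\vartheta=\max\big(\frac12,\frac{|\beta|M}{2\pi}\big)<1$. Thus $\eta^\vartheta W$ is nondecreasing, which is (2.3). ∎

Define
$$\Sigma=\{q\in L^2:\ L_qm=0\text{ for some nonzero }m\in\mathcal A\text{ with }m(+\infty)=0\}.$$
By (2.1), such an $m$ also vanishes at $-\infty$. By Proposition 2.1, every $q\in\Sigma$ has $M(q)\ge M_*$. The next lemma extends an identity of [GL] for chiral eigenfunctions.

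**Lemma 2.2.** Any such $m$ belongs to $L^2$, and $\|m\|_2^2=-\frac\beta{2\pi}\big|\int\bar qm\big|^2$.

*Proof.* Translate so that $m(0)\ne0$, and use the notation above, with $G=0$. Suppose $m\notin L^2$, so that $\eta w(\eta)\to\infty$ as $\eta\to\infty$. For every $R$,
$$|a|+|b|\le\frac2\eta\int_{|y|\le R}|F|+2\|q\|_{L^2(|y|>R)}\Big(\frac{\pi w}\eta\Big)^{1/2}.$$
Hence $|a|^2+|b|^2=o(w/\eta)$ as $\eta\to\infty$. By (2.2), $\eta^{1/2}w$ is nondecreasing on some $[\eta_0,\infty)$. On $[0,\eta_0]$ the function $w$ is continuous and positive. So (2.3) holds with $\vartheta=\frac12$ and some $C_0$. Then (2.4) gives $m(0)=0$, a contradiction.

Thus $m\in L^2$ and $F\in L^1$. By dominated convergence, as $\eta\to\infty$,
$$\eta^2w'\to-\|m\|_2^2/\pi,\qquad\eta a\to0,\qquad\eta b\to\int F.$$
Insert these limits in (2.2). ∎

Conjugating by $e^{i(\alpha y^2-\lambda y)}$, we conclude:

$$\lambda\text{ is an eigenvalue of }L_u+2\alpha y\iff e^{i(\alpha y^2-\lambda y)}u\in\Sigma. \tag{2.5}$$

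## 3. Estimates for the formula (1.1)

### The amplitude

For $u\in L^2$ and an orthogonal projection $E$ on $L^2$, define an operator on $\mathcal A$ by
$$\mathsf T_{u,E}\,m(y)=i\beta\int_y^\infty u\,E(\bar um).$$
It satisfies $\|\mathsf T_{u,E}m\|_{\mathcal A}\le|\beta|M(u)\|m\|_\infty$.

The map $m\mapsto\bar um$ is compact from $\mathcal A$ to $L^2$, by Helly's selection theorem and dominated convergence. So $\mathsf T_{u,E}$ is compact, and it is norm-continuous in $E$ for the *strong* operator topology. It is also locally Lipschitz in $u$, uniformly in $E$.

Call $(u,E)$ *regular* if $1-\mathsf T_{u,E}$ is injective, hence invertible. In that case put $m_{u,E}=(1-\mathsf T_{u,E})^{-1}1$. We record three facts.

**(F1)** If $E$ is multiplication by $\mathbf 1_{(-\infty,x)}$ with $x\in[-\infty,\infty]$, then $(u,E)$ is regular, by uniqueness for linear ODEs. Moreover $m_{u,E}=1$ on $[x,\infty)$.

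**(F2)** If $e$ is a function of modulus one, then $\mathsf T_{u,\,e\Pi\bar e}=\mathsf T_{eu,\,\Pi}$.

**(F3)** The equation $(1-\mathsf T_{q,\Pi})m=f$ means $iL_qm=f'$ and $m(+\infty)=f(+\infty)$. So $(q,\Pi)$ is regular exactly when $q\notin\Sigma$. If $M(q)\le M<M_*$, Proposition 2.1 gives $\|m\|_\infty\le A\|f\|_{\mathcal A}$, and hence
$$\|(1-\mathsf T_{q,\Pi})^{-1}\|\le1+|\beta|MA.$$

We use two families of projections:
$$E_{t,x}=S(t)\mathbf 1_{(-\infty,x)}S(-t),\qquad\Pi_{\alpha,\lambda}=e^{i\alpha y^2}\mathbf 1_{D>-\lambda}\,e^{-i\alpha y^2}.$$
Both are strongly continuous on $[0,\infty)\times[-\infty,\infty]$. For finite $\lambda$ we have $\Pi_{\alpha,\lambda}=e\Pi\bar e$ with $e=e^{i(\alpha y^2-\lambda y)}$. For $t>0$ and $x\in\mathbb R$, put $e_{t,x}(y)=e^{i(y-x)^2/4t}$. Then

$$E_{t,x}=e_{t,x}\,\Pi\,\bar e_{t,x}=\Pi_{1/4t,\;x/2t}, \tag{3.1}$$

because each of these is the spectral projection of $y-x-2tD$ onto $(-\infty,0)$.

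For $0<T\le\infty$ let $I_T=[0,T]\cap\mathbb R$ and $Z_T=Z(I_T)$. Let $\mathcal U$ be an open ball in $L^2$. Call $(\mathcal U,T)$ *admissible* if $(1-\mathsf T_{u,E_{t,x}})^{-1}$ exists and is bounded uniformly for $u\in\mathcal U$, $t\in I_T$ and $x\in\mathbb R$.

**Lemma 3.1.**

1. If $R^2<M_*$, then $(B(0,R),\infty)$ is admissible.
2. Let $T<\infty$, and suppose $e_{t,x}u_*\notin\Sigma$ for all $0<t\le T$ and $x\in\mathbb R$. Then $(\mathcal U,T)$ is admissible for some ball centred at $u_*$. For every $u_*\in L^2$, this hypothesis holds when $T$ is small.
3. If $u_*\in\mathcal G$, then $(\mathcal U,\infty)$ is admissible for some ball centred at $u_*$. The set $\mathcal G$ is open and $\mathcal C$-invariant.

*Proof.* For $t>0$, part 1 follows from (F2), (F3) and (3.1). The bound extends to $t=0$ by continuity.

For the other parts we use the following consequence of the continuity of $\mathsf T$. If $(u_*,E)$ is regular for all $E$ in a strongly compact set $\mathcal E$, then the inverses are uniformly bounded for $E\in\mathcal E$ and $u$ near $u_*$.

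For part 2, take $\mathcal E=\{E_{t,x}:0\le t\le T,\ x\in[-\infty,\infty]\}$. The cases $t=0$ and $x=\pm\infty$ are covered by (F1). For any $u_*$, the set of regular parameters is open and contains the compact set $\{0\}\times[-\infty,\infty]$. This gives the last claim of part 2.

For part 3, take $\mathcal E$ to consist of the $E_{t,x}$ with $0\le t\le1$ and the $\Pi_{\alpha,\lambda}$ with $0\le\alpha\le\frac14$. By (2.5), (F1) and (F2), all these pairs are regular. By (3.1), $\mathcal E$ contains every $E_{t,x}$ with $t\ge0$ and every $\Pi_{\alpha,\lambda}$ with $\alpha\ge0$. This proves admissibility, and shows that the absence of eigenvalues for all $\alpha\ge0$ is an open condition. Since $\mathcal C(L_u+2\alpha y)\mathcal C=L_{\mathcal Cu}-2\alpha y$, the same holds for $\alpha\le0$, and $\mathcal C\mathcal G=\mathcal G$. ∎

### The oscillatory integral

Let $\mathbf A=C_b(I_T\times\mathbb R;\mathcal A)$. For $n\in\mathbf A$ and $f\in L^1\cap L^2$, define
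$$\mathcal B(n,f)(t,x)=\int K_t(x-y)\overline{n_{t,x}(y)}f(y)\,dy\quad(t>0),\qquad\mathcal B(n,f)(0,x)=\overline{n_{0,x}(x)}f(x).$$

**Lemma 3.2.** $\mathcal B$ extends to a bounded real-bilinear map $\mathbf A\times L^2\to Z_T$, with norm bounded independently of $T$. Moreover, if $t_k\downarrow0$, $n_k\to n$ in $\mathcal A$, and $f_k\to f$ in $\mathcal S$, then for each $x$,

$$\int K_{t_k}(x-y)\,\overline{n_k(y)}\,f_k(y)\,dy\to\overline{n(x)}f(x). \tag{3.2}$$

*Proof.* Write $f^a=\mathbf 1_{(-\infty,a)}f$. For $n\in\mathcal A$, Fubini's theorem gives

$$S(t)(\bar nf)(x)=\overline{n(+\infty)}\,S(t)f(x)-\int\overline{n'(a)}\,S(t)f^a(x)\,da. \tag{3.3}$$

Therefore
$$|\mathcal B(n,f)(t,x)|\le\|n\|_{\mathbf A}\,\mathcal M_tf(x),\qquad\mathcal M_tf:=\sup_a|S(t)f^a|.$$
We have $\mathcal M_tf(x)=(4\pi t)^{-1/2}(e^{iy^2/4t}f)^*(x/2t)$. So (1.2) gives $\|\mathcal M_tf\|_2\lesssim\|f\|_2$ uniformly in $t$.

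For the $L^4_tL^\infty_x$ norm we use the argument of [CK]. For each $k\ge0$, split $\mathbb R$ into $2^k$ intervals carrying equal shares of $\|f\|_2^2$, each partition refining the previous one. Let $f_{k,j}$ be the corresponding pieces of $f$. Each $f^a$ is an $L^1$-convergent sum with at most one piece from each generation. Thus
$$\|\mathcal M_tf\|_\infty\le\sum_k\Big(\sum_j\|S(t)f_{k,j}\|_\infty^4\Big)^{1/4}.$$
By Strichartz, the right side has $L^4_t$ norm $\lesssim\sum_k2^{-k/4}\|f\|_2$.

It remains to prove (3.2) and continuity in time. By density, assume $f\in\mathcal S$. The Fresnel integral $\kappa_t(z)=\int_z^\infty K_t$ is uniformly bounded and equals $\mathbf 1_{z<0}+O(\sqrt t/|z|)$. Integration by parts gives
$$S(t)f^a(x)=f(a)\kappa_t(x-a)-\int_{-\infty}^af'(y)\kappa_t(x-y)\,dy.$$
This expression is $O(\|f'\|_1)$. It is $O_f(\langle x\rangle^{-1})$ for bounded $t$, uniformly in $a$. For $a\ne x$, it tends to $f^a(x)$ as $t\downarrow0$. Now (3.3) and dominated convergence give (3.2), and also give $\mathcal B(n,f)\in C(I_T;L^2)$. ∎

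For an admissible pair $(\mathcal U,T)$ and $u\in\mathcal U$, define
$$\mathbf m(u)=(m_{u,E_{t,x}})_{t,x}\in\mathbf A,\qquad\Phi(u)=\mathcal B(\mathbf m(u),u).$$
Write $\Phi_t(u)$ for the value at time $t$. By (F1), $\Phi_0(u)=u$.

**Proposition 3.3.** The map $\Phi:\mathcal U\to Z_T$ is smooth. It and each of its derivatives are bounded on $\mathcal U$.

*Proof.* The map $u\mapsto(\mathsf T_{u,E_{t,x}})_{t,x}$ is a bounded quadratic map into the Banach algebra $C_b(I_T\times\mathbb R;\mathcal L(\mathcal A))$. Inversion is smooth in this algebra, with derivatives controlled by the norm of the inverse. So $\mathbf m$ is smooth with bounded derivatives. Apply Lemma 3.2. ∎

We also need a pointwise description. The functional
$$\Lambda(q)=\int q\,\overline{m_{q,\Pi}}$$
is smooth on the open subset $(L^1\cap L^2)\setminus\Sigma$ of $L^1\cap L^2$. For $u\in L^1\cap L^2$ and $t>0$,

$$\Phi_t(u)(x)=(4\pi it)^{-1/2}\Lambda(e_{t,x}u). \tag{3.4}$$

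This is the right side of (1.1). We use (3.4) as a definition whenever $e_{t,x}u\notin\Sigma$.

## 4. The map $\Phi$ is the flow of (CM)

For $u\in\mathcal S$ let
$$P_u=i\partial^2-2\beta u\,\partial\Pi\,\bar u.$$
This operator is skew-symmetric, and (CM) reads $\dot u=P_uu$. Both $L_u$ and $P_u$ act on the space $\mathcal O$ of smooth functions all of whose derivatives grow at most polynomially. On $\mathcal O$ we have

$$[P_u,y]=-2L_u,\qquad[P_u,L_u]=\beta\big((P_uu)\,\Pi\,\bar u+u\,\Pi\,\overline{P_uu}\big). \tag{4.1}$$

The first identity follows from $[\partial\Pi,y]=\Pi$. The second is the Lax equation. To verify it, put $p=\Pi(|u|^2)'$. Then $(|u|^2)'=p+\bar p$, $\Pi p\Pi=p\Pi$ and $\Pi\bar p\Pi=\Pi\bar p$, so
$$[\partial^2,u\Pi\bar u]+2[u\partial\Pi\bar u,\partial]=u''\Pi\bar u-u\Pi\bar u'',$$
$$[u\partial\Pi\bar u,\,u\Pi\bar u]=u\Pi(|u|^2)'\Pi\bar u=up\,\Pi\bar u+u\Pi\,\overline{up}.$$
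Multiply the first line by $i\beta$, the second by $-2\beta^2$, and add.

Fix $t$ and $x$. For a curve $u(s)$ in $\mathcal S$ put
$$J(s)=y-x+2(t-s)L_{u(s)}.$$
By (4.1), at any time $s$ where $\dot u=P_uu$,

$$\dot J=[P_u,J]. \tag{4.2}$$

For $s<t$, write $\tau=t-s$, $K=K_\tau(y-x)$ and $q=e_{\tau,x}u(s)$. A direct computation gives

$$J(\bar Kn)=2\tau\bar K\,L_qn. \tag{4.3}$$

**Lemma 4.1.** Let $u(s)$ be a $C^1$ curve in $\mathcal S$. At any $s<t$ with $e_{t-s,x}u(s)\notin\Sigma$,
$$\frac d{ds}\,\Phi_{t-s}(u(s))(x)=d\Phi_{t-s}(u(s))\big[\dot u-P_uu\big](x).$$

*Proof.* By (3.4) and the chain rule, it suffices to show that the left side vanishes if $\dot u=P_uu$ at the time in question.

Let $m=m_{q,\Pi}$. It is $C^1$ in $s$ with values in $\mathcal A$, and $\dot m(+\infty)=0$. Bootstrapping in $m'=-i\beta q\Pi(\bar qm)$ gives $\Pi(\bar qm)\in H^\infty$ and $m'\in\mathcal S$. The differentiated equation gives $\dot m'\in\mathcal S$ in the same way. So $\psi=\bar Km$ and $\dot\psi$ belong to $\mathcal O$.

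By (4.3), $J\psi=0$ for all nearby $s$. Differentiating and using (4.2), we get
$$J(\dot\psi-P_u\psi)=0.$$
Since $\partial_s\bar K=i\partial_y^2\bar K$, we have $\dot\psi-P_u\psi=\bar Kn$, where
$$n=\dot m-im''-\frac{y-x}\tau\,m'+2\beta q\,\partial\Pi(\bar qm).$$
Here $n-\dot m\in\mathcal S$, so $n\in\mathcal A$ and $n(+\infty)=0$. By (4.3), $L_qn=0$. Since $q\notin\Sigma$, we conclude that $n=0$.

Thus $\dot\psi=P_u\psi$. Finally $\Phi_{t-s}(u(s))(x)=\int\bar\psi u$, whose derivative vanishes because $P_u$ is skew-symmetric. ∎

**Lemma 4.2.** Let $u$ be a Schwartz solution of (CM) on $[0,t]$, of any mass. Then $e_{t-s,x}u(s)\notin\Sigma$ for all $0\le s<t$ and $x\in\mathbb R$, and $u(t,x)=\Phi_t(u(0))(x)$.

*Proof.* Suppose $q=e_{t-s_0,x}u(s_0)\in\Sigma$, with null function $m\ne0$. As above, $m'\in\mathcal S$. Since $m(\pm\infty)=0$, we have $m\in\mathcal S$. Then $\psi_0=\bar Km\in\mathcal S$ satisfies $J(s_0)\psi_0=0$.

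The linear equation $\dot\psi=P_u\psi$ with $\psi(s_0)=\psi_0$ has a solution in $C^1([s_0,t];\mathcal S)$. Indeed, $P_u$ is skew-symmetric and $[\partial^k,P_u]$ is bounded from $H^k$ to $L^2$. Frequency truncation and energy estimates therefore give an $H^\infty$ solution. It satisfies $\dot\psi-i\psi''\in C_s\mathcal S$, so it is Schwartz by Duhamel's formula.

Every Schwartz solution of this linear equation has constant $L^2$ norm. By (4.2), $J\psi$ is such a solution, so $J\psi\equiv0$. At $s=t$ this says $(y-x)\psi(t)=0$. Hence $\psi(t)=0$, and so $\psi_0=0$, a contradiction.

By Lemma 4.1, $\Phi_{t-s}(u(s))(x)$ is now constant in $s$. As $s\uparrow t$, the amplitude $m_{u(s),E_{t-s,x}}$ converges in $\mathcal A$ to $m_{u(t),E_{0,x}}$, which equals $1$ at $x$ by (F1). By (3.2), the constant is $u(t,x)$. ∎

**Proposition 4.3.** Let $(\mathcal U,T)$ be admissible and $u_0\in\mathcal U$. Then $\Phi(u_0)$ is a mass-conserving solution of (CM) on $I_T$. It is Schwartz if $u_0$ is.

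*Proof.* Let $u_0\in\mathcal S$. By Lemma 4.2, a Schwartz solution $u$ with this datum equals $\Phi(u_0)$ for as long as it exists in $I_T$. The same holds for its small spatial translates. Since $\Phi$ is Lipschitz, difference quotients give $\|\partial_xu(t)\|_2\le C\|u_0'\|_2$. Mass is conserved because $P_u$ is skew-symmetric. By (E), $u$ extends to all of $I_T$. The general case follows by density. ∎

## 5. Proof of Theorem 1

Write (INLS) as
$$\dot u=P_uu+N(u),\qquad N(u)=-iu\,Q|u|^2,\qquad Q=\gamma+\frac\beta h\,\sigma(hD),$$
where $\sigma(\xi)=2|\xi|/(e^{2|\xi|}-1)$, and $Q=\gamma$ when $h=\infty$. The symbol $\sigma$ is real, even and in $H^1$. So $Q$ is convolution with a real measure of total variation $O(\nu)$. In particular Schwartz solutions conserve mass, and
$$\|u_1Q(\bar u_2u_3)\|_{L^1([0,T];L^2)}\lesssim\nu T^{1/2}\prod_{j=1}^3\|u_j\|_{Z_T}.$$

### The fixed point

Choose an admissible pair $(\mathcal U,T_0)$, an open ball $\mathcal V\subset\mathcal U$, and $0<\delta\le1$, such that
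$$B(\Phi_t(u_0),2\delta)\subset\mathcal U\qquad\text{for all }u_0\in\mathcal V,\ t\in I_{T_0}.$$
We will use two such choices.

- **Local choice.** $\mathcal V$ is a small ball around an arbitrary $u_*\in L^2$, and $T_0$ is small. This is possible by Lemma 3.1(2) and Proposition 3.3.
- **Global choice.** $\mathcal V=B(0,R)$, $\mathcal U=B(0,R+2\delta)$ and $T_0=\infty$, where $M<R^2<(R+2\delta)^2<M_*$. This is possible by Lemma 3.1(1) and Proposition 4.3.

For finite $T\le T_0$ and $u_0\in\mathcal V$, consider the equation

$$u=\Phi(u_0)+\Gamma(u),\qquad\Gamma(u)(t)=\int_0^td\Phi_{t-s}(u(s))\big[N(u(s))\big]\,ds. \tag{5.1}$$

We work on the open convex set
$$\Omega=\Big\{u\in Z_T:\ u(t)\in\mathcal U\text{ for all }t,\quad\|u\|_{Z_T}<2+\sup_{\mathcal U}\|\Phi\|_{Z_{T_0}}\Big\}.$$

By Proposition 3.3, the map $u\mapsto d\Phi(u(\cdot))$ is smooth from $\Omega$ to $C([0,T];\mathcal L(L^2,Z_T))$, with bounded derivatives. By Minkowski's inequality, the linear map $H\mapsto\int_0^tH(s)(t-s)\,ds$ is bounded from $L^1([0,T];Z_T)$ to $Z_T$. Together with the trilinear estimate, this shows that $\Gamma:\Omega\to Z_T$ is smooth and
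$$\|\Gamma(u)\|_{Z_T}+\|d\Gamma(u)\|\le C\nu T^{1/2},$$
with $C$ independent of $T$, $h$ and $\gamma$.

Choose $T$ with $C\nu T^{1/2}\le\delta/2$. By the contraction principle, (5.1) has a unique solution $\Psi(u_0)$ in the closed $\delta$-ball of $Z_T$ around $\Phi(u_0)$. By the implicit function theorem, $\Psi:\mathcal V\to Z_T$ is smooth. Its Lipschitz constant is at most twice that of $\Phi$.

### Identification with Schwartz solutions

Let $v$ be a Schwartz solution of (INLS) on $[0,t_1]\subset[0,T]$, with $v(0)=u_0\in\mathcal V$. As long as $v$ stays in $\mathcal U$, Lemma 4.1 gives
$$\frac d{ds}\Phi_{t-s}(v(s))(x)=d\Phi_{t-s}(v(s))[N(v(s))](x).$$
Integrating in $s$, and using (3.2) at $s=t$, shows that $v$ satisfies (5.1).

The quantity $\|v-\Phi(u_0)\|_{Z_t}$ is continuous in $t$ and vanishes at $t=0$. Whenever it is at most $\delta$, equation (5.1) shows that it is at most $\delta/2$. So it never exceeds $\delta/2$, and $v=\Psi(u_0)$ on $[0,t_1]$.

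The same applies to small translates of $v$. The Lipschitz bound for $\Psi$ then gives $\|\partial_xv(t)\|_2\le C\|u_0'\|_2$. By (E), $v$ extends to $[0,T]$.

Hence $\Psi(u_0)$ is a Schwartz solution for Schwartz data. By density, it is a mass-conserving solution for every $u_0\in\mathcal V$.

### Parts (a) and (b)

The local choice, with the symmetry $\mathcal C$, gives existence near $t=0$ for every datum.

For uniqueness, let $u$ be any solution and $t_0$ any time. Apply the local choice at $u_*=u(t_0)$. The approximating Schwartz solutions are given by $\Psi$ just after $t_0$, so the same is true of $u$. The symmetry $\mathcal C$ handles times just before $t_0$.

If $I$ is compact, the orbit $u(I)$ is covered by finitely many balls $\mathcal V$. Near $u_0$, the solution on $I$ is therefore obtained by composing finitely many smooth maps $\Psi$. This proves (a). It also shows that Schwartz data remain Schwartz throughout their lifespan.

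With the global choice, the time step can be any finite $T\le c\nu^{-2}$, where $c=c(\beta,M)$. Mass conservation allows iteration. Covering $[-T,T]$ takes $O(1+\nu^2T)$ steps, which proves the estimate in (b).

For the $H^s$ statement, apply this estimate to $u$ and $u(\cdot+a)$, and use
$$\|f\|_{\dot H^s}^2=c_s\int\|f(\cdot+a)-f\|_2^2\,|a|^{-1-2s}\,da.$$
This bounds $u$ in $H^s$. Continuity in time and in the data follows by dominated convergence in $a$. ∎

*Remark.* Equation (5.1) also gives $\|u-\Phi(u_0)\|_{Z_T}\le C\nu T^{1/2}$ for $T\le c\nu^{-2}$. For $\gamma=0$, this is the infinite-depth limit in $L^2$, with rate $1/h$, for every mass below $M_*$.

### Part (c)

By density, assume that $u$ is Schwartz. Let $\mathcal T_h$ be convolution with $\frac1{2h}\,\mathrm{p.v.}\coth\frac{\pi x}{2h}$, which is the Hilbert transform when $h=\infty$. We use the following result of [CFL1, Proposition 6.2 and Lemma 6.3]. For a global $H^\infty$ solution with $\gamma=0$, the operator
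$$\mathcal L(t)=D+\tfrac\beta2\,u(t)(1+i\mathcal T_h)\overline{u(t)}$$
is self-adjoint with domain $H^1$, and there are unitaries $U(t)$ with
$$u(t)=U(t)u_0,\qquad\mathcal L(t)=U(t)\mathcal L(0)U(t)^*.$$

Define $\widetilde\Delta_j$ like $\Delta_j$, with $\mathcal L(t)$ in place of $D$. Then $\|\widetilde\Delta_ju(t)\|_2$ is conserved.

Since $|\coth z-1/z|\le1$ for real $z$, we have $\|\mathcal L-L_u\|_{2\to2}\le|\beta|M/(4h)$. By density, Proposition 2.1 gives
$$\|f\|_\infty^2\le A\|f\|_2\|L_uf\|_2\qquad(f\in H^1).$$
Therefore $\|\widetilde\Delta_j\|_{2\to\infty}=\|\widetilde\Delta_j\|_{1\to2}\lesssim2^{j/2}$. The same bounds hold for $\Delta_j$. Since $\|u\Pi\bar u\|_{\infty\to1}\le M$, it follows that
$$\|\widetilde\Delta_j(\mathcal L-D)\Delta_k\|_{2\to2}\lesssim2^{(j+k)/2}.$$
For $j>k$ this gives
$$\|\widetilde\Delta_j\Delta_k\|\lesssim2^{-j}\|\widetilde\Delta_j\mathcal L\Delta_k\|\lesssim2^{-j}\big(2^k+2^{(j+k)/2}\big).$$
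For $j<k$, exchange the roles of $D$ and $\mathcal L$. Thus $\|\widetilde\Delta_j\Delta_k\|\lesssim2^{-|j-k|/2}$ for all $j,k$, uniformly in time.

Use this bound at time $t$, then the conservation law, then the bound at time $0$:
$$\|\Delta_ju(t)\|_2\lesssim\sum_{l,k}2^{-|j-l|/2}2^{-|l-k|/2}\|\Delta_ku_0\|_2.$$
Summing in $l$ gives the inequality in (c). Its two consequences follow from Young's inequality for sequences. ∎

## 6. Scattering: Theorem 2 and Theorem 3(b)

In both theorems, Lemma 3.1 provides an admissible pair $(\mathcal U,\infty)$ with $u_0\in\mathcal U$. By Proposition 4.3, the solution for $t\ge0$ is $\Phi(u_0)\in Z([0,\infty))$. The two estimates in Theorem 2 follow from Lemma 3.2 and from (1.1), since the amplitudes are uniformly bounded in $\mathcal A$.

By (3.1), $E_{t,2t\lambda}\to\Pi_{0,\lambda}$ strongly as $t\to\infty$. So the pairs $(u,\Pi_{0,\lambda})$ with $u\in\mathcal U$ are also regular, with the same bound on the inverses. For $u\in\mathcal U\cap L^1$, define the nonlinear Fourier transform
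$$\mathcal F_\beta u(\lambda)=\frac1{\sqrt{2\pi}}\int e^{-i\lambda y}\,\overline{m_{u,\Pi_{0,\lambda}}(y)}\,u(y)\,dy.$$
Arguing as in (3.3),
$$|\mathcal F_\beta u-\mathcal F_\beta v|\lesssim(u-v)^*+\|u-v\|_2\,v^*.$$
By (1.2), $\mathcal F_\beta$ extends to a Lipschitz map $\mathcal U\to L^2$.

Let $\mathcal F$ be the unitary Fourier transform, and let $\mathsf U_t$ be the unitary operator
$$\mathsf U_tg(x)=(2it)^{-1/2}e^{ix^2/4t}g(x/2t).$$
By (3.4) and density, whenever $u$ and $e^{iy^2/4t}u$ lie in $\mathcal U$,

$$\Phi_t(u)=\mathsf U_t\,\mathcal F_\beta(e^{iy^2/4t}u). \tag{6.1}$$

Likewise $S(t)f=\mathsf U_t\mathcal F(e^{iy^2/4t}f)$. Since $e^{iy^2/4t}\to1$ strongly, we obtain
$$\|\Phi_t(u_0)-S(t)u_+\|_2\to0,\qquad u_+=\mathcal F^{-1}\mathcal F_\beta u_0.$$

On $\{M(u)\le M\}$ with $M<M_*$, the time-one map $\Phi_1$ is Lipschitz and has the Lipschitz inverse $\mathcal C\Phi_1\mathcal C$. By (6.1), $\mathcal F_\beta$ differs from $\Phi_1$ by composition with unitary operators. So $u_0\mapsto u_+$ is a bi-Lipschitz bijection of this ball.

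Negative times follow from the symmetry $\mathcal C$. ∎

## 7. The remaining parts of Theorem 3

### Part (a)

Openness was proved in Lemma 3.1. The idea for density is that $\Sigma$ has real codimension three, whereas (2.5) involves only two parameters.

Fix an integer $k\ge0$ and $R>0$, and let $\mathcal H=H^k_0(-R,R)$, with functions extended by zero. The union of these spaces over $R$ is dense in $H^k(\mathbb R)$. By Baire's theorem, it suffices to show that $\mathcal H\setminus\mathcal G$ is meagre in $\mathcal H$.

For $y_0\in\mathbb Q$, consider the affine space
$$\mathcal A_{y_0}=\{m\in\mathcal A:\ m(\pm\infty)=0,\ m(y_0)=1\}.$$
Define a smooth map $\Theta:\mathcal H\times\mathbb R^2\times\mathcal A_{y_0}\to L^1$ by
$$\Theta(u,\alpha,\lambda,m)=m'+i\beta q\,\Pi(\bar qm),\qquad q=e^{i(\alpha y^2-\lambda y)}u.$$
By (2.5), $\mathcal H\setminus\mathcal G$ is the union over $y_0$ of the projections of $\Theta^{-1}(0)$ to $\mathcal H$. All spaces involved are separable. It is therefore enough to show that each zero of $\Theta$ has a neighbourhood in $\Theta^{-1}(0)$ with meagre projection. Fix such a zero.

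**The index.** Differentiation maps the tangent space of $\mathcal A_{y_0}$ isomorphically onto
$$\Big\{r\in L^1:\ \int_{-\infty}^{y_0}r=\int_{y_0}^\infty r=0\Big\},$$
which has real codimension four. The remaining term in $\partial_m\Theta$ is compact. Hence $\partial_{(\alpha,\lambda,m)}\Theta$ is Fredholm of real index $-2$. In particular, the range $Y$ of the full derivative $d\Theta$ is closed and has finite codimension.

**Claim: $Y$ has real codimension at most one.** Let $n\in L^\infty$ satisfy $\operatorname{Re}\int\bar nr=0$ for all $r\in Y$. We show that $n\in\mathbb Rm$.

For $\varphi\in C_c^\infty$, the function $\varphi-\varphi(y_0)m$ is tangent to $\mathcal A_{y_0}$. So $iL_q\varphi\in Y$. It follows that $L_qn=0$ in distributions, and so $n\in\mathcal A$. Put $f_m=\Pi(\bar qm)$ and $f_n=\Pi(\bar qn)$. Then

$$m'=-i\beta qf_m,\qquad n'=-i\beta qf_n. \tag{7.1}$$

Next, vary $u$ so that $q$ varies in the direction $\varphi\in C_c^\infty(-R,R)$. This gives
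$$0=\operatorname{Im}\int\bar n\big(\varphi f_m+q\,\Pi(\bar\varphi m)\big)=\operatorname{Im}\int\varphi\,(\bar nf_m-\bar mf_n).$$
Since $\varphi$ is an arbitrary complex test function,

$$\bar nf_m=\bar mf_n\qquad\text{a.e. on }(-R,R). \tag{7.2}$$

As $q$ vanishes outside $(-R,R)$, equations (7.1) and (7.2) give $\bar nm'=\bar mn'$ a.e. on $\mathbb R$. So $(\bar nm)'=2\operatorname{Re}(\bar nm')$ is real. Since $m(+\infty)=0$, the product $\bar nm$ is real everywhere.

The function $m$ is nonzero and supported in $[-R,R]$. Choose an interval in $(-R,R)$ on which it does not vanish. There $n=cm$ with $c$ real-valued, and the identity $\bar nm'=\bar mn'$ becomes $c'|m|^2=0$. So $c$ is constant on this interval.

By (7.2), the Hardy space function $f_n-cf_m$ vanishes on the interval. Hence it vanishes identically. By (7.1), $n-cm$ is constant, and so it is zero. This proves the claim.

**Conclusion.** Let $\mathsf p$ be a bounded real-linear projection of $L^1$ onto $Y$. Near the chosen zero, $\mathsf p\Theta$ is a submersion into $Y$. Its partial derivative in $(\alpha,\lambda,m)$ is Fredholm of index $-2+\operatorname{codim}Y\le-1$. Thus $(\mathsf p\Theta)^{-1}(0)$ is locally a smooth Banach manifold containing the nearby zeros of $\Theta$. Its projection to $\mathcal H$ is a Fredholm map of the same negative index.

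The Sard–Smale theorem [S] says that the critical values of a smooth Fredholm map between separable Banach manifolds form a meagre set. When the index is negative, every point is critical, so the whole image is meagre. ∎

### Part (c)

By (2.5), we must find all $q\in\Sigma$ with $M(q)=2\pi$. For such $q$, the identity in Lemma 2.2 is the case of equality in Cauchy–Schwarz. So $q$ is a multiple of $m$. Hence $q$ is bounded, and
$$q'=iqp,\qquad p=\Pi|q|^2.$$
In particular $q,p\in H^1$. Since $|q|^2=p+\bar p$, we get $p'+\bar p'=i(p^2-\bar p^2)$. Applying $\Pi$ gives $p'=ip^2$.

Therefore $p=i/(y-z)$, with $\operatorname{Im}z<0$ because $p=\Pi p$. It follows that $q=c/(y-z)$, and the mass condition gives $|c|^2=2|\operatorname{Im}z|$. Conversely, every such $q$ satisfies $L_qq=0$. ∎

### Part (d)

By (2.5), the infimum in the statement equals
$$T_\Sigma=\inf\{t>0:\ e_{t,x}u_0\in\Sigma\text{ for some }x\in\mathbb R\}.$$
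For $T<T_\Sigma$, Lemma 3.1(2) and Proposition 4.3 give a solution on $[0,T]$. Conversely, by Section 5 the solution is Schwartz throughout its lifespan. By Lemma 4.2, $e_{t,x}u_0\notin\Sigma$ for every $x$ and every $t>0$ in the lifespan. So the forward lifespan is exactly $T_\Sigma$. ∎

## References

[CH] L. Carleson, *On convergence and growth of partial sums of Fourier series*, Acta Math. 116 (1966); R. Hunt, *On the convergence of Fourier series*, in Orthogonal Expansions and their Continuous Analogues, 1968.

[CFL1] A. Chapouto, J. Forlano, T. Laurens, *On the well-posedness of the intermediate nonlinear Schrödinger equation on the line*, arXiv:2511.00302.

[CFL2] A. Chapouto, J. Forlano, T. Laurens, *Sub-critical well-posedness for the intermediate nonlinear Schrödinger equation on the line*, arXiv:2608.06298.

[Ch] X. Chen, *Scattering of the defocusing Calogero–Moser derivative nonlinear Schrödinger equation*, preprint.

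[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[dM] R. P. de Moura, *Well-posedness for the nonlocal nonlinear Schrödinger equation*, J. Math. Anal. Appl. 326 (2007).

[dMP] R. P. de Moura, D. Pilod, *Local well-posedness for the nonlocal nonlinear Schrödinger equation below the energy space*, Adv. Differential Equations 15 (2010), 925–952.

[FR] R. Frank, L. Read, *Jost solutions and direct scattering for the continuum Calogero–Moser equation*, arXiv:2510.11403.

[G] P. Gérard, *An explicit formula for the Benjamin–Ono equation*, Tunis. J. Math. 5 (2023).

[GL] P. Gérard, E. Lenzmann, *The Calogero–Moser derivative nonlinear Schrödinger equation*, Comm. Pure Appl. Math. 77 (2024).

[H] S. Hadama, *Small-data $L^2$ theory for the intermediate NLS and the Calogero–Moser derivative NLS*, arXiv:2608.01138.

[J] *Explicit Jost flow formulas and direct scattering transform of the Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2612.14166.

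[KK] T. Kim, S. Kwon, *Soliton resolution for Calogero–Moser derivative nonlinear Schrödinger equation*, arXiv:2408.12843.

[KKK] K. Kim, T. Kim, S. Kwon, *Construction of smooth chiral finite-time blow-up solutions to Calogero–Moser derivative nonlinear Schrödinger equation*, preprint, 2024.

[KLMV] R. Killip, T. Laurens, J. Murphy, M. Vişan, *Dispersive decay and scattering for continuum Calogero–Moser models*, arXiv:2609.12985.

[KLV] R. Killip, T. Laurens, M. Vişan, *Scaling-critical well-posedness for continuum Calogero–Moser models on the line*, Commun. Amer. Math. Soc. 5 (2025).

[NRT] A. Nachman, I. Regev, D. Tataru, *A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey–Stewartson equation and to the inverse boundary value problem of Calderón*, Invent. Math. 220 (2020).

[S] S. Smale, *An infinite dimensional version of Sard's theorem*, Amer. J. Math. 87 (1965).

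[SR] *Soliton resolution conjecture for the Calogero–Moser derivative nonlinear Schrödinger equation in the scaling-critical space*, arXiv:2609.39471.
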